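# Four-Manifold Geography and the Least Number of Basic Classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each lattice point with $\chi_h\ge2$ and $c_1^2\le\chi_h-3$, we determine the least positive number of Seiberg–Witten basic classes of a simply connected 4-manifold. It is $2(\chi_h-c_1^2-2)$ if $c_1^2>0$, and $2^{-c_1^2}(\chi_h-1)$ if $c_1^2\le0$. This replaces the generalized Noether inequality of Mariño, Moore and Peradze by an optimal one, and needs no hypothesis of superconformal simple type. The proof combines sum rules from nonabelian monopoles with the convex geometry of the basic classes. No gluing hypothesis is used.

## 1. Introduction

A 4-manifold lying far below the Noether line is expected to have many basic classes, if it has any. Mariño, Moore and Peradze [1] proved this for manifolds of "superconformal simple type" (SST): the number $B$ of basic classes up to sign is at least $[(\chi_h-c_1^2)/2]$. For $b_1=0$, the SST property was derived for abundant manifolds in [2], assuming a conjecture on $PU(2)$ monopoles. It was derived without abundance in [3], assuming a hypothesis on gluing maps. Both papers lead to the bound of [1].

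In this paper we find the optimal bound. Suppose that $H_1(X;\mathbb Z)=0$, that $b_2^+>1$, and that $X$ has $N>0$ basic classes. With no further hypothesis, we show that

$$
N\ \ge\ \begin{cases}2\max(1,\ \chi_h-c_1^2-2), & c_1^2>0,\\[2pt] 2^{-c_1^2}\max(1,\ \chi_h-1), & c_1^2\le0.\end{cases}\tag{1.1}
$$

Off the line $c_1^2=0$, the inequality $c_1^2\ge\chi_h-2B-1$ of [1] therefore improves to $c_1^2\ge\chi_h-B-2$. Below that line the bound on $B$ becomes exponential. For manifolds that have basic classes, this also answers Problem 6 of Stern [4].

Sections 2 and 3 state the sum rules. Section 4 proves (1.1), in a form that allows other first homology groups, and shows that it is sharp. Section 5 contains the gauge theory.

## 2. Basic classes and sum rules

Throughout, $X$ is a closed, connected, oriented smooth 4-manifold with $b_2^+>1$, and

$$\chi_h=\tfrac14(\chi+\sigma),\qquad c_1^2=2\chi+3\sigma,\qquad c=\chi_h-c_1^2 .$$

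Let $H$ be the lattice $H^2(X;\mathbb Z)/\text{torsion}$. For $K\in H$, let $SW(K)$ be the sum of the invariants $SW(\mathfrak s)$ over the $\mathrm{Spin}^c$ structures whose first Chern class maps to $K$. We call $K$ *basic* if $SW(K)\neq0$. When $H_1(X;\mathbb Z)$ has no torsion, this is the usual notion.

We write $S$ for the set of basic classes, put $N=|S|$, and assume $N>0$. The set $S$ is finite, its elements are characteristic, and $SW(-K)=(-1)^{\chi_h}SW(K)$ [5]. The simple type theorem of He, Li and Wang ([6, Corollary 1.3], as stated in [7, Theorem 2.1]) says that $SW(\mathfrak s)\ne0$ implies $c_1(\mathfrak s)^2=c_1^2$.

**Definition 2.1.** $X$ has *strong simple type* if each monopole moduli space $M_{\mathfrak s}$ of positive dimension is rationally null-homologous in the space of irreducible configurations modulo gauge.

If $b_1=0$, that space has the homotopy type of $\mathbb{CP}^\infty$, so the condition always holds by [6]. For $b_1>0$ it asks that the invariants with insertions from $H_1(X)$ vanish too.

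Fix a characteristic $\upsilon\in H$ and put $\epsilon(K)=(-1)^{(\upsilon^2+\upsilon\cdot K)/2}$. Following [1], $X$ is *SST* if

$$\sum_{K\in S}\epsilon(K)\,SW(K)\,\psi(K)=0\tag{2.1}$$

for every polynomial $\psi$ of degree at most $c-4$. Replacing $K$ by $-K$ multiplies $\epsilon(K)SW(K)$ by $(-1)^c$, so (2.1) then holds in degree $c-3$ as well. We will use only the following consequence.

(2.2) *If $X$ is SST, a polynomial that is nonzero at exactly one point of $S$ has degree at least $c-2$.*

## 3. Two theorems about Seiberg–Witten invariants

For $K,K'\in S$ define the integer

$$d(K,K')=-\tfrac14(K-K')^2=\tfrac12(K\cdot K'-c_1^2).$$

It depends only on $K+K'$.

**Theorem 3.1.** *Let $X$ have strong simple type, and let $K_1,K_2\in S$ have $d=d(K_1,K_2)>0$. If $0\le p<d$ and $h_1,\dots,h_p\in H$ are pairwise orthogonal, then*

$$\sum_{K+K'=K_1+K_2}\epsilon(K)\,SW(K)\,SW(K')\prod_{i=1}^p h_i\cdot(K-K')=0.\tag{3.1}$$

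Since $\epsilon(K')=(-1)^d\epsilon(K)$, exchanging $K$ and $K'$ multiplies a term by $(-1)^{d+p}$. The useful cases are those with $p\equiv d$ mod 2.

The argument of [6] works with products of two monopole moduli spaces, and this suggested looking for a quadratic sum rule. We have seen only excerpts of [6], so Theorem 3.1 may overlap with results there.

**Theorem 3.2.** *Let $X$ have strong simple type. Suppose that $H$ contains a hyperbolic plane orthogonal to $c_1(\mathfrak s)$ for all $\mathfrak s$ with $SW(\mathfrak s)\ne0$. Then $X$ is SST.*

For $b_1=0$ this is the main theorem of [2], with its conjectural hypothesis removed. Both theorems are proved in section 5.

## 4. The sharp bound on the number of basic classes

**Theorem 4.1** (Sharp generalized Noether inequality). *Let $X$ have strong simple type and $N>0$ basic classes. Suppose that $H_1(X;\mathbb Z)$ has no torsion, or that $X$ is SST. Then (1.1) holds. In particular it holds whenever $H_1(X;\mathbb Z)=0$.*

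*For all integers $\chi_h\ge2$ and $c_1^2\le\max(0,\chi_h-3)$, equality is attained by a simply connected manifold.*

Let $P$ be the convex hull of $S$, and $V$ its real span. Since $S=-S$, we have $0\in P$ and $\dim P=\dim V$. The next two lemmas assume only strong simple type.

**Lemma 4.2.** *There are pairwise orthogonal classes $w,e_1,\dots,e_k\in H$, with $e_i^2=-1$, such that:*

1. *the $2^k$ classes $w\pm e_1\pm\dots\pm e_k$ are the vertices of a face $F$ of $P$;*
2. *$j:=w^2=c_1^2+k$ is nonnegative, and $|w\cdot K|\le j$ for all $K\in S$;*
3. *if $K\in S$ and $w\cdot K=j$, then $K\cdot e_i=\pm1$ for all $i$.*

*Proof:* First consider an edge $[K_1,K_2]$ of $P$ with $d=d(K_1,K_2)>0$. Its line meets the quadric $K^2=c_1^2$ in only two points, so (3.1) has just two terms. If $d\ge2$, take $p\in\{0,1\}$ congruent to $d$ mod 2, and $h_1\cdot(K_1-K_2)\ne0$ if $p=1$. The two terms are then equal and nonzero, which is impossible. Hence $K_1-K_2=2e$ with $e\in H$ and $e^2=-1$.

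Now let $w\in P$ have maximal square, and choose it in the relative interior of a face $F$ of least possible dimension $k$. The direction space of $F$ is orthogonal to $w$ and negative semidefinite. It is negative definite, since along a null direction we could move $w$ to a smaller face without changing its square.

Two integral vectors of square $-1$ in a negative definite space are orthogonal or equal up to sign. So the edge vectors of $F$ are $\pm2e_1,\dots,\pm2e_k$, with the $e_i$ orthogonal of square $-1$. The edges at a vertex $K$ span the direction space. Thus for each $i$ one of $K\pm2e_i$ is a vertex. It has the same square as $K$, so $K\cdot e_i=\pm1$ and this vertex is the reflection of $K$ in $e_i$. This proves (1), and shows that $w\in H$ and $w^2=c_1^2+k$.

Since $0\in P$, we have $j\ge0$. Maximality along the segment from $w$ to $K\in S$ gives $w\cdot K\le j$, and (2) follows by symmetry.

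For (3), write $K=w+v+\sum\kappa_ie_i$ with $v$ orthogonal to $w$ and the $e_i$. The $\kappa_i$ are odd. For small $t>0$, the point $w+tv$ is a convex combination of $K$ and a point of $F$, so $v^2\le0$. From $K^2=j-k$ we get $\sum\kappa_i^2=k+v^2\le k$. ♠

**Lemma 4.3.** *If $c_1^2=-m<0$, then $N\ge2^{m-1}(\dim V-k)$.*

*Proof:* The face $F$ lies in at least $\dim V-k$ faces $F'$ of dimension $k+1$, and any two of them meet only in $F$. It suffices to find $2^{m-1}$ basic classes in each $F'\setminus F$.

Write the points of $F'$ as $w+tv+\sum\kappa_ie_i$, where $v$ is orthogonal to the $e_i$, $t\ge0$, and $t=0$ exactly on $F$. Let $K_2=w+t_0v+\sum\kappa_ie_i$ be a basic class in $F'$ with least positive $t$. Put $K_1=w-\sum\operatorname{sign}(\kappa_i)e_i$. Then

$$K_1\cdot K_2=w\cdot K_2+\sum|\kappa_i|\ge-j+k=m,$$

so $d=d(K_1,K_2)\ge m$.

If $K_1+K_2$ is a sum of two basic classes, both lie in $F'$. By minimality of $t_0$, exactly one lies in $F$, and it is a vertex $K_s=w+\sum s_ie_i$ with $s\in\{\pm1\}^k$. Set

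$$K_s'=K_1+K_2-K_s,\qquad g(s)=\epsilon(K_s)SW(K_s)SW(K_s').$$

The function $g$ is not identically zero.

Choose $h_0\in H$ orthogonal to the $e_i$, with $h_0\cdot v\neq0$. Given a set $I$ of at most $d-2$ indices, apply (3.1) to the $e_i$ with $i\in I$, adding $h_0$ if needed to make $p\equiv d$ mod 2. The factor $h_0\cdot(K_s-K_s')$ is a nonzero constant, and $e_i\cdot(K_s-K_s')=-2s_i+\text{const}$. Hence $\sum_sg(s)\psi(s)=0$ for all polynomials $\psi$ of degree at most $d-2$.

A nonempty set of fewer than $2^{d-1}$ vertices of a cube has an element singled out by at most $d-2$ coordinates. To find it, repeatedly fix a nonconstant coordinate at its less frequent value. Therefore $g$ has at least $2^{d-1}$ nonzero values, and the corresponding $K_s'$ are the required classes. ♠

*Proof of Theorem 4.1:* If $c_1^2>0$, then $0\notin S$ and $N\ge2$. If $c_1^2=-m\le0$, Lemma 4.2 gives $N\ge2^{m+j}$. We may therefore assume $\chi_h\ge3$ and $c\ge3$.

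*The SST case with $c_1^2>0$.* Write $S=\{\pm K_1,\dots,\pm K_B\}$. The $K_i$ have the same nonzero square, so no two are proportional. For each $i\ge2$ choose a linear form vanishing at $\pm K_i$ but not at $K_1$. Multiply these by an affine function vanishing at $-K_1$ but not at $K_1$. The product has degree $B$, so (2.2) gives $B\ge c-2$.

*The SST case with $c_1^2=-m\le0$.* For $s\in\{\pm1\}^k$ consider the nonempty set

$$S_s=\{K\in S:\ w\cdot K=j,\ \ K\cdot e_i=s_i\text{ for all }i\}.$$

On $S$ we have $w\cdot K\equiv j$ mod 2. By Lemma 4.2, the polynomial

$$\prod_{l=1}^{j}(w\cdot K-j+2l)\ \prod_{i=1}^k(K\cdot e_i+s_i)$$

is nonzero on $S_s$ and zero on the rest of $S$. With $|S_s|-1$ further affine factors it isolates one point. Thus (2.2) gives

$$|S_s|\ge c-1-j-k=\chi_h-1-2j.$$

If $j=0$, summing over $s$ gives (1.1). If $j>0$, the sets $\pm S_s$ are all disjoint. With $r=\max(1,\chi_h-1-2j)$ we obtain

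$$N\ge2^{m+j+1}r\ge2^m(2j+1)r\ge2^m(r+2j)\ge2^m(\chi_h-1).$$

*The torsion-free case.* Suppose that (1.1) fails. We show that $X$ is SST, which contradicts the preceding cases.

If $c_1^2\ge0$, put $H'=H$ and $\rho=\dim V$, and note that $N\ge2\rho$. If $c_1^2<0$, let $H'$ be the orthogonal complement of the $e_i$, put $\rho=\dim V-k$, and use Lemma 4.3 together with $N\ge2^{m+j}$. In both cases the failure of (1.1) gives

$$\rho\le2\chi_h-3,\qquad \sigma(H')<-7\chi_h,$$

since $\sigma(H')$ equals $c_1^2-8\chi_h$ or $j-8\chi_h$, respectively. The lattice $H'$ is unimodular, with positive index $b_2^+\ge2\chi_h-1$. So both of its indices exceed $\rho$, and its rank is at least $3\rho+3$.

Let $T\subset H'$ be the lattice of classes orthogonal to $S$. It is even, because basic classes are characteristic, and $H'/T\cong\mathbb Z^\rho$. Let $T_0$ be a complement to the radical of $T$. Then $T_0$ is indefinite, of rank at least $\operatorname{rank}H'-2\rho\ge\rho+3$. Its discriminant group is a quotient of $H'/T$, so it is generated by $\rho$ elements.

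By [8, Corollary 1.13.5], an even nondegenerate indefinite lattice splits off a hyperbolic plane if its rank exceeds the minimal number of generators of its discriminant group by at least 3. Theorem 3.2 now shows that $X$ is SST.

*Equality.* The elliptic surface $E(\chi_h)$ blown up $m$ times has $c_1^2=-m$ and $2^m(\chi_h-1)$ basic classes.

For $0<c_1^2\le\chi_h-3$ we use constructions of Fintushel and Stern [9]; compare [4, Figure 1]. Put $n=c_1^2+3$. Write $E(n)$ as the fiber sum of $E(2)$ with an $E(n-2)$ having a section and a fiber of type $I_{9(n-2)}$. A section and $n-4$ components of this fiber form a tautly embedded configuration $C_{n-2}$. Its rational blowdown $Y(n)$ has $\chi_h=n$, $c_1^2=n-3$, and exactly two basic classes $\pm K$. It is simply connected, since the next component of the fiber kills $\pi_1(\partial C_{n-2})$.

The summand $E(2)$ contains a nucleus disjoint from a fiber and a section [10], and this nucleus survives in $Y(n)$. Let $\Theta$ be the class of its torus. Fiber summing with $r=\chi_h-n$ copies of $E(1)$ along parallel copies of the torus preserves simple connectivity and $c_1^2$. It multiplies the Seiberg–Witten series by $(e^\Theta-e^{-\Theta})^r$. The result has $2(r+1)=2(\chi_h-c_1^2-2)$ basic classes. ♠

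When $c_1^2>\max(0,\chi_h-3)$ the bound is $2$. It is attained by the manifolds of [11] and by minimal surfaces of general type with $b_2^+>1$.

## 5. Derivation of the sum rules from nonabelian monopoles

We use rank two monopoles with $f=1$ or $f=2$ spinors. The case $f=1$ is the cobordism of Pidstrigach and Tyurin [12], developed in [13]. The usual difficulty comes from abelian solutions in the lower levels of the Uhlenbeck compactification. In our situation these are null-homologous. We add parameters to the equations until the null-homologies themselves consist of solutions. Their contributions then vanish, and we never need to describe their neighborhoods.

### The equations

Fix a metric, a $\mathrm{Spin}^c$ structure $W$ with connection, and a Hermitian bundle $E=\mathbb C\oplus L$. *Level $\ell$* refers to the bundle with the same $c_1$ and with $c_2$ lowered by $\ell\ge0$.

Clifford multiplication identifies $i\Lambda^+$ with the trace-free Hermitian endomorphisms of $W^+$. For $\phi\in W^+\otimes E$, let $q(\phi)$ be the part of $\phi\phi^*$ that is trace-free on $W^+$. The symbols $\operatorname{tr}$ and $(\ )_0$ denote the trace and trace-free part on $E$. We write $\Phi=(\phi_i)_{i\le f}$.

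*For Theorem 3.2, take $f=1$.* We may assume that $p:=c-3\ge0$. Let $e,e'$ be a standard basis of the hyperbolic plane, and put $\Lambda=e+(2-2\chi_h)e'$. Choose $W$ with $SW(W)\ne0$, and $L$ with $c_1(W^+)+c_1(L)=\Lambda$ in $H$. Let $h_1,\dots,h_p\in H$ be arbitrary. The connection $A$ has fixed determinant, and the equations are

$$(F_A^+)_0=\mu(\Phi):=q(\phi_1)_0,\qquad D_A\phi_1=0.\tag{5.1}$$

*For Theorem 3.1, take $f=2$.* Choose $W$ and $W\otimes L$ with classes $K_1$ and $K_2$. The unknowns are a $U(2)$ connection $A$, two spinors, a coexact imaginary 1-form $a$, and an imaginary self-dual harmonic form $\omega$ with $\|\omega\|\le R$. The equations are

$$(F_A^+,d^+a)=G\bigl(\mu(\Phi)-(\eta\,1,\omega)\bigr),\qquad D_{A-a}\phi_1=0,\qquad D_{A+a}\phi_2=0,\tag{5.2}$$

where

$$\mu(\Phi)=\bigl(q(\phi_1)+q(\phi_2),\ \operatorname{tr}q(\phi_2)-\operatorname{tr}q(\phi_1)\bigr),\qquad G(\xi,b)=\bigl(\xi+\tfrac12(\operatorname{tr}\xi)1,\ \tfrac12b\bigr).$$

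Here $\eta=R\omega_0+\eta_0$, with $\omega_0$ a fixed nonzero self-dual harmonic form and $|\eta_0|\le1$. The map $G$ is positive definite. We append to (5.2) a component $\zeta\in\mathbb C^{d-1-p}$, which is identically zero until we perturb the equations.

Write either system as $\mathcal F(x)=0$, with $x$ of class $L^8_1$ and $\mathcal F(x)$ of class $L^8$. The gauge group consists of pairs $(g,z)$ modulo common scalars. Here $g$ is a unitary automorphism of the bundle, of constant determinant if $f=1$, and $z\in U(1)^f$. It acts by $\phi_i\mapsto\bar z_ig\phi_i$ and $\zeta\mapsto z_1\bar z_2\zeta$.

Put $\delta(x)=\int|\phi_1|^2$ for $f=1$. For $f=2$ put $\delta(x)=\int|\phi_1\wedge\phi_2|^2$, where $\phi_1\wedge\phi_2\in W^+\otimes W^+\otimes\Lambda^2E$. We call $x$:

- *free* if its stabilizer is trivial;
- *abelian* if the bundle has a parallel splitting $L_1\oplus L_2$ with each $\phi_i$ a nonzero section of $W^+\otimes L_i$; its *type* is $\mathfrak t=(\mathfrak s_i)_{i\le f}$, where $\mathfrak s_i=W\otimes L_i$;
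- *pure* if $f=1$, $\Phi=0$ and $A$ is irreducible;
- *forbidden* if $\|\omega\|=R$, or if $\delta(x)=0$ and $x$ is neither free nor pure.

Let $\mathfrak a(x)$ be the $*$-algebra of pairs $(u,z)$, with $u$ a parallel endomorphism and $z\in\mathbb C^f$, satisfying $u\phi_i=z_i\phi_i$ and $u^*\phi_i=\bar z_i\phi_i$. The stabilizer of $x$ is its unitary group modulo scalars. So if $x$ is not free, $\mathfrak a(x)$ contains a nontrivial projection. If also $\delta(x)>0$, this projection shows that $x$ is abelian, with stabilizer a circle.

**Lemma 5.1.** *We have $|\Phi|^2\le C|\mu(\Phi)|$. The data can be chosen so that there are no forbidden solutions at any level, and the abelian solutions of type $\mathfrak t$ form a compact manifold $M_{\mathfrak t}$, regular for the abelian equations. For $f=1$ it is $M_{\mathfrak s_1}$. For $f=2$ it is $M_{\mathfrak s_1}\times M_{\mathfrak s_2}$ or empty, and it is the product whenever $SW(\mathfrak s_1)SW(\mathfrak s_2)\ne0$.*

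*Proof:* In an orthonormal basis of $W^+$ write $\phi=(\alpha,\beta)$. Up to constants, the components of $q(\phi)$ are $\alpha\alpha^*-\beta\beta^*$ and $\alpha\beta^*$. They are both scalar only if $\phi=0$.

For $f=2$, suppose $\mu(\Phi)=0$. Then $\operatorname{tr}q(\phi_i)=0$, so $\alpha_i\perp\beta_i$ and $|\alpha_i|=|\beta_i|$. If $\Phi\neq0$, the equation $\alpha_1\beta_1^*=-\alpha_2\beta_2^*$ makes $\alpha_2$ parallel to $\alpha_1$ and $\beta_2$ parallel to $\beta_1$. This contradicts $\sum\alpha_i\alpha_i^*=\sum\beta_i\beta_i^*$. The first assertion follows by homogeneity.

Let $f=1$. A splitting has $c_1(L_1)-c_1(L_2)=K-\Lambda$ in $H$, with $K$ characteristic. This class is nonzero, since $\Lambda\cdot e'=1$ and $e'^2=0$. A generic metric therefore excludes forbidden solutions.

The abelian equations are the monopole equations for $\mathfrak s_1$, and they are regular for a generic determinant connection. Indeed, let $(b,\psi)$ be a cokernel element orthogonal to the variations of that connection. Then $b$ is harmonic. The cokernel equations force first $\psi=0$ and then $b=0$ on the dense open set where $\phi_1\neq0$.

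Let $f=2$, and put $\nu=\mu(\Phi)-(\eta1,\omega)$. The Weitzenböck formula gives

$$\langle G\nu,\nu\rangle+\langle\operatorname{tr}F_A^+,\eta\rangle\le C\|\Phi\|^2\le C'(R+\|\nu\|)$$

in $L^2$ norms. The pairing of $\operatorname{tr}F_A^+$ with $\omega_0$ is fixed by $c_1(E)$, and its pairing with $\eta_0$ is $O(\|\nu\|)$. So $\|\nu\|^2\le C''R$ for large $R$, uniformly in $\ell$ and $\eta_0$. Hence

$$\|\mu(R^{-1/2}\Phi)-(\omega_01,\omega/R)\|=O(R^{-1/2}).\tag{5.3}$$

Suppose that at a point $\mu(\Phi)=(\omega_01,\omega')$ with $\omega_0\neq0$. Diagonalize $\omega_0$, and form the $2\times2$ matrices $I=(\alpha_1\ \alpha_2)$ and $J=(\beta_1\ \beta_2)$. Then $II^*-JJ^*$ is a positive scalar and $IJ^*=0$. So $I$ is invertible, $J=0$, and $I$ is a multiple of a unitary matrix. It follows that $\omega'=0$ and $\phi_1\wedge\phi_2\ne0$.

Since $\mu$ is proper, its image is closed, and so is the image of the cone $\{\phi_1\wedge\phi_2=0\}$. Letting $R\to\infty$ in (5.3), we conclude that for large $R$ every solution has $\|\omega\|<R$ and $\delta>0$.

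On an abelian configuration put $B_1=A_1-a$ and $B_2=A_2+a$. The curvature equations become

$$F_{B_1}^+=2q(\phi_1)-2\eta+\tfrac12\omega,\qquad F_{B_2}^+=2q(\phi_2)-2\eta-\tfrac12\omega,\qquad 4d^+a+\omega=F_{B_2}^+-F_{B_1}^+ .$$

The last equation determines $a$, and determines $\omega$ from $\mathfrak t$ alone. What remains is a pair of independent monopole equations. Take $R$ larger than $\|\omega\|$ for the finitely many types with $SW(\mathfrak s_1)SW(\mathfrak s_2)\ne0$, and then take $\eta_0$ generic. ♠

We compute indices at the splitting used to define $E$. The abelian problem has dimension zero. The remaining complex indices are:

- $-c_1(L)^2-2\chi_h$ from the off-diagonal part of $A$;
- $\chi_h+\frac12\Lambda^2$ (for $f=1$) or $2\chi_h$ (for $f=2$) from the remaining spinor components;
- $-(d-1-p)$ from $\zeta$, when $f=2$.

The total is $p+1$ in both cases. The expected dimensions at level $\ell$ are therefore

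$$2p+1-(8-2f)\ell\ \ \text{(free solutions)},\qquad 2p-2-8\ell\ \ \text{(pure solutions)}.\tag{5.4}$$

### Perturbations

Like the holonomy perturbations of [13], ours must be continuous under bubbling. We build them from low eigenfunctions.

Fix a smooth *reference* configuration $x_0$, with spinors $\phi_i^0$. Let $x$ be any configuration, at any level. For an $L^2_1$ homomorphism $u$ from the bundle of $x_0$ to that of $x$, and for $z\in\mathbb C^f$, put

$$Q(u,z)=\|\nabla u\|^2+\sum_i\|u\phi_i^0-z_i\phi_i\|^2+\sum_i\|u^*\phi_i-\bar z_i\phi_i^0\|^2,$$

where $\nabla$ uses both connections. Let $(u_\alpha,z_\alpha)$ be an orthonormal eigenbasis of $Q$, with eigenvalues $\lambda_\alpha$.

Choose a smooth cutoff $\beta$, equal to $1$ near $0$ and supported in $(-1,1)$. Choose also a smooth element $\theta=(\xi,b,\psi_i,\zeta)$ of the target of $\mathcal F$ at $x_0$. Define

$$T_{x_0,\theta}(x)=\sum_\alpha\beta(\lambda_\alpha)\bigl(u_\alpha\xi u_\alpha^*,\ \ b,\ \ \bar z_{\alpha,i}u_\alpha\psi_i,\ \ z_{\alpha,1}\bar z_{\alpha,2}\zeta\bigr).\tag{5.5}$$

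For $f=1$ we omit $b$ and $\zeta$, and take the trace-free part of the first entry. If $x_0$ is pure, we use $Q(u)=\|\nabla u\|^2$ and keep only the first entry.

The sum (5.5) is independent of the eigenbasis and equivariant in $x$. It is unchanged by a gauge transformation of $(x_0,\theta)$.

**Lemma 5.2.**

1. *$T$ is smooth in $(x_0,\theta,x)$. Its derivative in $x$ is compact, and each of its derivatives in $x$ is bounded on bounded sets.*
2. *$\|T(x)\|_{L^\infty}$ and $\|\nabla_AT(x)\|_{L^2}$ are bounded independently of $x$ and its level.*
3. *Suppose that $x_n\to x$ in $C^0_{\rm loc}$ off a finite set, under bundle identifications there, with $\Phi_n$ bounded in $L^8$. Then $T(x_n)\to T(x)$ in $L^8$.*
4. *Let $\beta$ have sufficiently small support. If $x_0$ is free, abelian or pure, and $\theta$ is fixed by its stabilizer, then $T(x_0)$ is $\theta$ with its components multiplied by positive constants. If $x_0$ is free, $T$ vanishes at all non-free $x$. If $x_0$ is pure, $T$ vanishes whenever $A$ is reducible.*

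*Proof:* (1) The operator of $Q$, from $L^8_1\oplus\mathbb C^f$ to $L^8_{-1}\oplus\mathbb C^f$, depends polynomially on the two configurations in the $C^0$ norm. Its spectral projections, and hence $T$, are smooth in that norm. The inclusion $L^8_1\subset C^0$ is compact.

(2) We have $Q\ge\|\nabla u\|^2$, and $\operatorname{Tr}e^{-\nabla^*\nabla}\le4\operatorname{Tr}e^{-\Delta}$ by [14]. So the number of eigenvalues below $1$ is uniformly bounded. Each corresponding eigenfunction has $\|\nabla u\|\le1$. Pairing its equation with $u$ and completing the square gives

$$\tfrac12\Delta|u|^2\le|u|^2+\sum|\phi_i^0|^2 .$$

Since $\int|u|^2\le1$, this bounds $\sup|u|$.

(3) Sections vanishing near the finite set are dense in $L^2_1$, and on them $Q_n\to Q$. Conversely, consider normalized pairs $(u_n,z_n)$ with $Q_n$ bounded. By the Kato and Sobolev inequalities, the $u_n$ are bounded in $L^4$. A subsequence therefore converges in $L^2$, and the limit has $Q\le\liminf Q_n$. By the min-max principle the eigenvalues converge, and eigenbases converge along subsequences. The bound in (2) upgrades the convergence to $L^8$.

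(4) At $x=x_0$ the kernel of $Q$ is spanned by the identity, or in the abelian case by the two orthogonal projections in $\mathfrak a(x_0)$. This gives the first claim.

Now let $x_0$ be free. Suppose there are non-free $x_n$ and normalized $(u_n,z_n)$ with $Q_n(u_n,z_n)\to0$. A nontrivial projection in $\mathfrak a(x_n)$ splits $Q_n$ orthogonally. We may thus assume that $u_n\oplus z_n$ is nowhere invertible. We have $\nabla(u_n^*u_n)\to0$ in $L^1$, and

$$u^*u\phi_i^0-|z_i|^2\phi_i^0=u^*(u\phi_i^0-z_i\phi_i)+z_i(u^*\phi_i-\bar z_i\phi_i^0).$$

So a subsequence of $(u_n^*u_n,|z_{n,i}|^2)$ converges in $L^1$ to a nonzero, noninvertible element of $\mathfrak a(x_0)=\mathbb C$. This is impossible. The pure case is the same. ♠

We always take $\beta$ as in (4). One $\beta$ works for all references of the same kind near a given one, since $Q^{1/2}$ is Lipschitz in $x_0\in C^0$, uniformly in $x$.

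For $f=2$ we multiply $T$ by a cutoff in $\omega$ that vanishes at $\|\omega\|=R$. For abelian references with $\delta>0$ we also multiply by a cutoff in $\delta(x)$ that vanishes at $0$. These cutoffs are taken to be $1$ at the references.

All the resulting perturbations vanish at forbidden configurations, so they create no forbidden solutions. Those with free or pure reference also vanish at abelian configurations.

### Compactness

Consider the equations

$$\mathcal F(x)=\Psi(x,v)+\tau(x),\qquad v\in\bar D,\tag{5.6}$$

where $D\subset\mathbb R^n$ is an open ball about $0$. Here $\Psi$ is a smooth family of finite sums of perturbations with abelian references, with $\Psi(x,0)=0$. The term $\tau$ is a rapidly convergent sum of perturbations with free or pure references.

**Lemma 5.3.** *Only finitely many levels contain solutions of (5.6), and the ideal solutions form a compact space in the Uhlenbeck topology. The abelian solutions have finitely many types, and those of each type form a compact set.*

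*Proof:* The Dirac equations read $D\Phi=\psi$, with $\psi$ bounded as in Lemma 5.2(2). By Lemma 5.1, the curvature term in the Weitzenböck formula is at least $C^{-1}|\Phi|^4-C|\Phi|^2$. Integration bounds $\Phi$ in $L^4$, hence $F_A^+$ in $L^2$ and $a$ in $L^2_1$. The Chern–Weil formula then bounds $\ell$ and $\|F_A\|_{L^2}$.

Kato's inequality gives $\Delta|\Phi|\le C|\Phi|+|D^*\psi|$, and the right side is bounded in $L^2$. The operator $(\Delta+1)^{-1}$ preserves positivity and maps $L^2$ to $L^{16}$. So $\Phi$ is bounded in $L^{16}$, $F_A^+$ in $L^8$, and $a$ in $L^8_1$.

Uhlenbeck's gauge fixing theorem [15] now applies as in [16, §4.4]. Any sequence of solutions has a subsequence converging weakly in $L^8_{1,\rm loc}$, modulo gauge, off a finite set. Since $F^+$ does not concentrate, each point of concentration carries a positive integral charge.

A connection with $L^2$ curvature on a punctured ball extends as an $L^2_1$ connection [15]. Elliptic regularity then extends the limit in $L^8_1$, on a bundle of the corresponding level. By Lemma 5.2(3) and the convergence of $\delta$, the limit solves (5.6) and the convergence is strong off the finite set.

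For abelian solutions, Hodge theory bounds the full curvature in $L^8$, so there is no bubbling. Their limits have $A$ reducible and are not forbidden, so they are abelian. ♠

Let $Z$ be the space of solutions over $D$, at all levels, modulo gauge. We topologize it as the quotient of the Uhlenbeck space that forgets the bubble points. This is a closed equivalence relation, because configurations equivalent off a finite set are equivalent. So $Z$ is locally compact and metrizable, and $v:Z\to D$ is proper.

The abelian locus $Z_{\rm ab}=\coprod Z_{\mathfrak t}$ is closed and does not depend on $\tau$. All homology below has rational coefficients.

### Removing the null-homologous types

Call $\mathfrak t$ *essential* if each $M_{\mathfrak s_i}$ has dimension zero and each $SW(\mathfrak s_i)$ is nonzero. Essential types occur only at level $0$. Indeed, $(c_1(L_1)-c_1(L_2))^2$ equals $c_1^2+\Lambda^2$ for $f=1$, and $-d$ for $f=2$.

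**Lemma 5.4.** *One can choose $\Psi$ and $D$ so that $v^*:H^n_c(D)\to H^n_c(Z_{\mathfrak t})$ is zero for every inessential $\mathfrak t$.*

*Proof:* If $M_{\mathfrak t}$ is empty, the proper map $v|_{Z_{\mathfrak t}}$ misses $0$ and there is nothing to prove. For each of the finitely many other inessential types, some factor $M_{\mathfrak s_i}$ bounds rationally in its irreducible configuration space. This follows from strong simple type in positive dimension, and from $SW(\mathfrak s_i)=0$ in dimension zero.

Thus $M_{\mathfrak t}$ bounds among abelian configurations with $\delta>0$ and $\|\omega\|<R$. For $f=2$ we keep the other factor in its moduli space. Its spinor is nonzero on a dense set, which ensures $\delta>0$.

Thicken a finite complex carrying this null-homology, and smooth the map. We obtain an open set $O$ in a Euclidean space, a smooth family $x(y)$, $y\in O$, of smooth abelian configurations modulo gauge, and a map $\iota:M_{\mathfrak t}\to O$ with $x(\iota(m))=m$. The cycle $\iota(M_{\mathfrak t})$ bounds in a compact set $O_0\subset O$.

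By Lemma 5.2(4) there is a smooth family $\theta(y)$ with

$$T_{x(y),\theta(y)}(x(y))=\mathcal F(x(y)).$$

Let $\gamma$ be a compactly supported cutoff on $O$, equal to $1$ on $O_0$. Add parameters $(y,t)$ to $v$, and add the term $t\gamma(y)T_{x(y),\theta(y)}$ to $\Psi$.

Now set all other parameters to zero. We can move the cycle $M_{\mathfrak t}$ through solutions: first move $y$ linearly from $0$ to $\iota(m)$ with $t=0$, and then move $t$ from $0$ to $1$. The moved cycle bounds in the set of solutions $\{(x(y),y,1):y\in O_0\}$. So $M_{\mathfrak t}$ bounds in a compact set of abelian solutions of (5.6).

By Lemma 5.2(4), finitely many further linear parameters make the parametrized abelian equations regular along these compact sets. Take $D$ large enough to contain their images.

The regular part $U\subset Z_{\mathfrak t}$ is an open oriented manifold in which $M_{\mathfrak t}=v^{-1}(0)$ bounds. Represent the generator of $H^n_c(D)$ with support near $0$. Its pullback is the extension by zero of the Poincaré dual of $M_{\mathfrak t}$ in $U$, and so it vanishes. ♠

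### The cobordism

*Proof of Theorems 3.1 and 3.2:* Represent the $h_i$ by connected embedded surfaces $\Sigma_i$, with no triple intersections. For $f=2$ the classes are orthogonal, so by tubing we make the surfaces disjoint.

Choose a countable dense family of free and pure references, elements $\theta$, and cutoffs. By Lemma 5.2, the values of these perturbations at any free solution span a dense subspace of the target. At a pure solution the same holds for the curvature equation.

The Sard–Smale theorem gives a $\tau$ for which the free and pure solutions at every level are manifolds, of dimension $n$ plus (5.4). Reducibility on $\Sigma_i$ is a condition of infinite codimension. We may therefore also assume that all these solutions restrict irreducibly to each $\Sigma_i$.

Let $\mathcal L_i$ be the determinant line bundle of the Dirac operator on $\Sigma_i$ coupled to $\operatorname{End}E$. As in [16, §5.2], choose generic sections $s_i$ of $\mathcal L_i$ over the irreducible connections on $\Sigma_i$. Let $Y$ be the set of free solutions at level $0$ where all the $s_i$ vanish. It is a manifold of dimension $n+1$, oriented by [17].

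A limit of $Y$ at level $\ell$ has at most $\ell$ bubble points, each lying on at most $3-f$ surfaces. If the limit is free or pure, it satisfies $s_i=0$ for all the other surfaces. By (5.4), free limits with $\ell\ge1$ lie in manifolds of dimension at most

$$n+1-(8-2f)\ell+2(3-f)\ell=n+1-2\ell .$$

Pure limits lie in manifolds of dimension at most $n-2$.

Thus $\bar Y\setminus(Y\cup Z_{\rm ab})$ has dimension at most $n-1$. The fundamental class of $Y$ therefore extends to a Borel–Moore class on $\bar Y\setminus Z_{\rm ab}$. Let

$$\sum_{\mathfrak t}\xi_{\mathfrak t}\in\bigoplus_{\mathfrak t}H_n^{BM}(Z_{\mathfrak t})$$

be its boundary. By exactness this maps to zero in $H_n^{BM}(Z)$, so

$$\sum_{\mathfrak t}v_*\xi_{\mathfrak t}=0\quad\text{in }H_n^{BM}(D)=\mathbb Q.\tag{5.7}$$

By Lemma 5.4, only essential types contribute.

For an essential type we compute $v_*\xi_{\mathfrak t}$ over a neighborhood of $v=0$. The points of $M_{\mathfrak t}$ lie at level $0$. Each has an ordinary Kuranishi model

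$$\mathbb R^n\times\mathbb C^r\longrightarrow\mathbb C^{r-p-1},$$

equivariant for scalar multiplication by the stabilizer circle. For generic small $v$, the link is the zero set of a transverse section of $\mathcal O(1)^{r-p-1}$ on $\mathbb{CP}^{r-1}$. It is therefore homologous to a linear $\mathbb{CP}^p$.

The intersection number of $Y$ with this link is, up to sign, the product of the weights of the circle on the $\mathcal L_i$. By the index theorem on $\Sigma_i$, these weights are $2h_i\cdot(c_1(L_1)-c_1(L_2))$, up to a common sign.

It remains to compare signs. By Donaldson's orientation formula [17], the orientations defined by two splittings $L_1\oplus L_2$ and $L_1'\oplus L_2'$ of $E$ differ by

$$(-1)^{(c_1(L_1)-c_1(L_1'))^2}=\epsilon(c_1(\mathfrak s_1))\,\epsilon(c_1(\mathfrak s_1')).$$

The Dirac summands have the same indices for all essential types, so they introduce no further relative sign. Up to one nonzero constant, then,

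$$v_*\xi_{\mathfrak t}=\epsilon(c_1(\mathfrak s_1))\prod_{i\le f}SW(\mathfrak s_i)\ \prod_{i=1}^ph_i\cdot\bigl(c_1(L_1)-c_1(L_2)\bigr).$$

For $f=2$, insert this in (5.7) and sum over the choices of $L$ that differ by torsion. The result is (3.1).

For $f=1$ we obtain

$$\sum_{K\in S}\epsilon(K)SW(K)\prod_{i=1}^{c-3}h_i\cdot(K-\Lambda)=0,$$

and by linearity this holds for real $h_i$. On $V$ we have $e'\cdot(K-\Lambda)=-1$, so every affine function on $V$ has the form $h\cdot(K-\Lambda)$. Hence (2.1) holds for all polynomials of degree at most $c-3$. ♠

Two hypotheses in Theorem 4.1 remain when $H_1(X;\mathbb Z)\ne0$. We have not removed strong simple type when $b_1>0$, although the SST case with $c_1^2>0$ does not use it. We have also not removed the SST hypothesis when $H_1$ has torsion, where invariants of different $\mathrm{Spin}^c$ structures can cancel in $SW(K)$.
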